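# Non-Adaptive Local Decoding of Insertions and Deletions: Constructions, Applications, and Lower Bounds

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper studies **non-adaptive locally decodable codes for insertions and deletions**, whose decoder fixes all of its queries before it sees the corrupted word. Gupta (STOC 2024) conjectured that such a decoder must read $\Omega(n)$ symbols to recover one bit of an $n$-bit message, however long the code is.

- We **disprove this conjecture**. We give binary codes that tolerate a constant fraction of insertions and deletions and are decoded with $2^{O(\sqrt{\log n\log\log n})}$ **non-adaptive queries**.
- The conjecture **fails even at near-linear block length**.
- We prove a **nearly matching lower bound**. Non-adaptive decoding with $q$ queries at block length $M$ forces $\log n=O(\log q\cdot\log\log M)$. The previous bound had $q$ in place of $\log q$.

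As a consequence, the smallest achievable value of $\max(q,\log M)$ is $2^{(\log n)^{1/2+o(1)}}$. The construction builds on the locally decodable position labels behind the long-distance synchronization strings of Haeupler and Shahrasbi.

## 1 Introduction

A **locally decodable code** (LDC) lets a decoder recover any message bit from a few symbols of a corrupted codeword [KT00]. For Hamming errors, the standard decoders choose all their queries at once. Insertions and deletions (insdels) make this hard. A $\delta$ fraction of them can move a symbol by a $\delta$ fraction of the block length, so the decoder does not know where to look.

The known insdel LDCs [OP15, BBGKZ20] solve this by searching. They label each short block with its address and find a wanted block by a noisy binary search. This takes polylogarithmically many queries, but the search is adaptive. Gupta [G24] proved that constantly many queries never suffice. She conjectured that without adaptivity nothing beats reading a constant fraction of $n$ symbols.

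Haeupler and Shahrasbi [HS18] observed that writing the codewords of an insdel code back to back gives a string in which a short corrupted window reveals its own position. This is the idea behind their explicit, locally decodable **long-distance synchronization strings**. We use it to measure, after all queries have been made, how much the channel has stretched the codeword.

This one measurement turns out to be enough. We show that most pieces of the received word are, over a wide range of scales, almost exactly shifted and uniformly stretched copies of the codeword. We design a code whose decoder does not care about the shift. The decoder queries one pattern for every possible stretch, and the labels tell it afterwards which pattern to use.

## 2 Results, Organization, and Related Work

We now state the results, explain where they are proved, and compare them with earlier work. Throughout, $n$ is the message length, $M$ is the block length, and $q$ is the number of queries.

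### 2.1 Non-Adaptive Decoding with Subpolynomially Many Queries

Conjecture 1.2 of [G24] asserts the following. For every deletion fraction $\varepsilon>0$ and every alphabet there is a constant $B$ such that no non-adaptive $q$-query deletion LDC of any length has $n>Bq$. We know of no earlier non-adaptive insdel LDC with $q=o(n)$ and a constant error fraction.

**Theorem 2.1.** *There is a constant $\delta>0$ such that for all large $n$ there is a binary code with*
$$q,\ \log M\ \le\ 2^{O(\sqrt{\log n\log\log n})}$$
*whose non-adaptive decoder recovers any message bit with probability at least $0.9$ after any $\delta M$ insertions and deletions. The decoder runs in time $2^{O(\sqrt{\log n\log\log n})}$, and each codeword bit is computable in time $n^{O(1)}$.*

Theorem 2.1 follows from a two-parameter construction, which is given in Section 5.

### 2.2 Position Labels and Straight Scales

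Section 4 provides two tools. The first is a binary version of the position labels of [HS18], with buffers between codewords as in [SZ99, BBGKZ20].

The second shows that the alignment between the sent and the received word is nearly affine at most scales. Its proof is an energy increment argument. Such arguments are familiar from regularity lemmas for words [APP13], and Gupta [G24] used one over scales for her impossibility result. Here the argument helps the decoder. The codeword carries one copy of the data for each of many ranges of scales, and the adversary cannot bend the alignment in most of them.

Blocki, Cheng, Grigorescu, Li, Zheng, and Zhu [BCGLZZ21] noted that a shift alone does not seem to defeat the Hadamard code. We obtain shift invariance from finite differences of a homogeneous low-degree extension (cf. [BFLS91]).

Our code has $m$ nested levels. Each level multiplies the message length by $m^m$ and the number of queries by only $m^{O(1)}$. Trying all stretches and reading all copies costs a factor $m^{O(m)}$, but this is paid once for all levels together. Hence $n=m^{m^2}$ and $q=m^{O(m)}$.

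### 2.3 Application: Sublinear Decoding at Near-Linear Length

The codes of Theorem 2.1 have length $\exp(n^{o(1)})$. Section 6 shows that the conjecture also fails for short codes.

**Theorem 2.2.** *With the same $\delta$ and success probability, for all large $n$ there are non-adaptive binary insdel LDCs with*
$$M\le n\,2^{\sqrt{\log n}},\qquad q\le n\cdot\exp\left(-\Omega\left(\frac{(\log\log n)^2}{\log\log\log n}\right)\right).$$
*Moreover, for every constant $B$ and all large $n$ there are such codes with $M=O_B(n)$ and $q\le n/B$.*

### 2.4 A Nearly Matching Lower Bound

For a constant error fraction and a constant advantage over guessing, the bound of [BCGLZZ21] gives $\log n=O(q\log\log M)$. Section 7 improves the dependence on $q$ exponentially for non-adaptive decoders.

**Theorem 2.3.** *Every non-adaptive binary deletion LDC with constant error fraction, constant advantage, and $q\ge2$, $M\ge4$ satisfies $\log n=O(\log q\cdot\log\log M)$.*

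For example, polynomial length forces $q\ge n^{\Omega(1/\log\log n)}$, whereas the earlier bound was $\Omega(\log n/\log\log n)$. Adaptive decoders achieve polylogarithmic $q$ at this length [OP15], so adaptivity gives a superpolynomial saving.

Writing down $q$ query positions takes $q\log M$ bits, which makes $\max(q,\log M)$ a natural measure of decoding cost. Theorems 2.1 and 2.3 determine it up to a factor $\sqrt{\log\log n}$ in the exponent.

**Corollary 2.4.** *For every sufficiently small constant error fraction, the minimum of $\max(q,\log M)$ over non-adaptive binary insdel LDCs with success probability $0.9$ lies between $2^{\Omega(\sqrt{\log n})}$ and $2^{O(\sqrt{\log n\log\log n})}$.*

We do not know whether much longer codes allow fewer queries, or whether $q=n^{o(1)}$ is possible at polynomial length.

## 3 Definitions and Preliminaries

**String notation.** Positions start at $0$, and $s[t,t')$ is the substring from position $t$ up to but excluding $t'$. For a function $g$ on the integers, $g[t,t')$ is the sum of its values on that interval. We write $x_+=\max(x,0)$. Logarithms are binary.

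**Edit distance and alignments.** $ED(s,y)$ is the least number of insertions and deletions that turn $s$ into $y$. Fix an optimal alignment of $s$ with $y$. Let $\psi(t)$ be the length of the shortest prefix of $s$ containing all symbols matched to $y[0,t)$, and put
$$g(t)=\psi(t+1)-\psi(t),\qquad e(t)=|g(t)-1|.$$
Thus $e(t)=1$ if $y_t$ was inserted. Otherwise $e(t)$ counts the symbols deleted just before the match of $y_t$. It follows that $\sum_t e(t)\le ED(s,y)$ and, for $t\le t'$,
$$ED\big(y[t,t'),\,s[\psi(t),\psi(t'))\big)\le e[t,t'),\qquad |\psi(t')-\psi(t)-(t'-t)|\le e[t,t'). \tag{1}$$

**Definition 3.1 (Non-adaptive insdel LDC).** A map $C:\{0,1\}^n\to\{0,1\}^M$ is a *non-adaptive $(q,\delta,\varepsilon)$ insdel LDC* if it has a randomized decoder with two properties.

- The decoder chooses at most $q$ positions of the received word $y$, using only the index $i$, the length $|y|$, and its coins.
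- Whenever $ED(C(x),y)\le\delta M$, it outputs $x_i$ from those symbols with probability at least $1/2+\varepsilon$.

For a *deletion LDC*, the second property is required only when $y$ is a subsequence of $C(x)$.

We use one earlier construction.

**Theorem 3.2 (Schulman and Zuckerman [SZ99]).** *There is a constant $0<\alpha\le1$ such that for every $\ell_0$ there is a binary code with $\ell_0$ message bits and block length $b=O(\ell_0)$ that corrects $\alpha b$ insertions and deletions. Encoding and decoding take polynomial time.*

## 4 Locally Decodable Position Labels and Straight Scales

Section 4.1 shows how to read a packet of data near an arbitrary position of the received word. Section 4.2 shows that sums of a nonnegative function grow almost linearly at most scales.

### 4.1 Reading a Packet from a Short Window

**Lemma 4.1.** *There is a constant $0<\beta\le1$ with the following property. For every $\ell_0$ there are a map $\Pi:\{0,1\}^{\ell_0}\to\{0,1\}^{\ell}$ with $\ell=O(\ell_0)$ and a procedure* Read, *both running in polynomial time, such that the following holds.*

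*Let $s=\Pi(\mu_0)\cdots\Pi(\mu_{N-1})$ with $N\ge100$, let $M=N\ell$, and suppose $ED(s,y)\le M/10$. Call $t<M/2$ **quiet** if $e[t,t+3\ell)\le\beta\ell$. For every quiet $t$,* Read *applied to $y[t,t+3\ell)$ returns $\mu_a$ for some $a$ with $|a-\psi(t)/\ell|\le3$.*

*Proof.* Let $c_1\cdots c_b$ be the encoding of $\mu$ from Theorem 3.2, and set
$$\Pi(\mu)=1^{3b}\ \,0c_11\ \,0c_21\ \cdots\ 0c_b1,\qquad \ell=6b.$$
By padding the message we may assume $\alpha b\ge410$. Put $\lambda=\lfloor\alpha b/410\rfloor$ and $\beta=\alpha/4920$, so that $\beta\ell\le\lambda$.

For a string $u$, let $\mathrm{par}(u)$ list the middle bits of all length-3 substrings that start with $0$ and end with $1$. Then $\mathrm{par}(\Pi(\mu))=c_1\cdots c_b$. One edit removes and creates at most five length-3 substrings in total, so
$$ED(\mathrm{par}(u),\mathrm{par}(u'))\le5\,ED(u,u').$$

Read tries each $t'\in[t,t+2\ell]$. It sets $u=y[t',t'+\ell)$, decodes $\mathrm{par}(u)$ to some $\mu$, and accepts if $ED(u,\Pi(\mu))\le4\lambda$. It returns the first accepted $\mu$, or a default value if there is none.

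Let $t$ be quiet. All windows below lie within their strings, because $t<M/2$, $N\ge100$, and $ED(s,y)\le M/10$. By (1), for each $t'$ the window $u'=s[\psi(t'),\psi(t')+\ell)$ satisfies $ED(u,u')\le2\lambda$.

*Some $t'$ is accepted.* Let $a=\lceil\psi(t)/\ell\rceil$ and take the first $t'\ge t$ with $\psi(t')\ge a\ell$. By (1), $t'\le t+2\ell$ and $\psi(t')\le a\ell+\lambda$. Hence $ED(u,\Pi(\mu_a))\le4\lambda$. Since $20\lambda\le\alpha b$, the string $\mathrm{par}(u)$ decodes to $\mu_a$, which is accepted.

*Every accepted value is correct.* If $\mu$ is accepted at $t'$, then $ED(u',\Pi(\mu))\le6\lambda$. In an alignment of this cost, matched positions differ by at most $6\lambda$. The first half of $\Pi(\mu)$ has no zeros, so the first half of $u'$ has at most $12\lambda$ zeros.

Write $\psi(t')=a\ell+o$ with $|o|\le\ell/2$. The first half of $u'$ contains $|o|$ consecutive symbols from the second half of a packet, and hence at least $\lfloor|o|/3\rfloor$ zeros. So $|o|\le38\lambda$, and
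$$ED(\Pi(\mu),\Pi(\mu_a))\le6\lambda+2|o|\le82\lambda.$$
The two underlying codewords are therefore within distance $410\lambda\le\alpha b$, which forces $\mu=\mu_a$. Finally, $|a\ell-\psi(t)|\le2\ell+\lambda+38\lambda\le3\ell$. ∎

### 4.2 Most Scales Are Straight

Fix positive integers $\ell,A,W$ and an even $\Gamma\ge2$. Let $f$ be a nonnegative function on the integers in $[0,\ell\Gamma^W)$. A *$w$-cell* is an interval $[c\ell\Gamma^w,(c+1)\ell\Gamma^w)$ with $c$ an integer. Let $f_w(t)$ be the mean of $f$ on the $w$-cell containing $t$.

**Definition 4.2.** Let $I$ be a $(w+1)$-cell on which $f$ has mean $\rho$. We call $f$ *flat on $I$* if the mean of $|f_w-\rho|$ on $I$ is at most $1/A$.

**Lemma 4.3.** *Choose $w\in\{0,\dots,W-1\}$ and then a $(w+1)$-cell $I$, both uniformly. With probability at least $1-16A^2/W$, either the mean of $f$ on $I$ exceeds $2$ or $f$ is flat on $I$.*

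*Proof.* The function $\varphi(x)=(2-x)_+^2$ is convex and differentiable, and takes values in $[0,4]$ for $x\ge0$. For $x,\rho\ge0$,
$$\varphi(x)\ge\varphi(\rho)+\varphi'(\rho)(x-\rho)+\mathbf 1[\rho\le2]\,(\rho-x)_+^2.$$
Indeed, this is an equality when $x\le\rho\le2$, and otherwise it is just convexity.

Substitute $x=f_w(t)$ and $\rho=f_{w+1}(t)$, and average over $t$. The linear term vanishes. Summing over $w$ telescopes, and gives
$$\sum_{w<W}\mathbb E_t\big[\mathbf 1[f_{w+1}\le2]\,(f_{w+1}-f_w)_+^2\big]\le4.$$
The mean $\Delta$ of $|f_w-\rho|$ on $I$ equals twice the mean of $(\rho-f_w)_+$. By Cauchy–Schwarz, $\mathbb E_{w,I}\big[\mathbf 1[\rho\le2]\Delta^2\big]\le16/W$. Markov's inequality finishes the proof. ∎

**Lemma 4.4.** *Let $f$ be flat on a $(w+1)$-cell $I$, with mean $\rho\le2$. Fix integers $o\ge0$ and $h\ge A\ell\Gamma^w$ with $o+h\le|I|/2$. If $u_0$ is uniform in the first half of $I$ and $u=u_0+o$, then*
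$$\mathbb E\,\big|f[u,u+h)-\rho h\big|\le10h/A.$$

*Proof.* For fixed $0\le r<h$, the point $u+r$ is uniform on half of $I$. So the expectation of a nonnegative function at $u+r$ is at most twice its mean on $I$. This gives $\mathbb E\,|f_w[u,u+h)-\rho h|\le2h/A$.

The sums $f[u,u+h)$ and $f_w[u,u+h)$ differ only on the $w$-cells containing the two endpoints. Their difference is at most $\ell\Gamma^w\big(f_w(u)+f_w(u+h-1)\big)$ in absolute value. This has expectation at most $4\rho\,\ell\Gamma^w\le8h/A$. ∎

## 5 Non-Adaptive Local Decoding

This section proves the following theorem. We define the code in Section 5.1. In Section 5.2 we decode it from an approximate multidimensional arithmetic progression of positions. In Section 5.3 we find such a progression without adaptivity.

**Theorem 5.1.** *There are constants $\delta,c>0$ such that for all integers $m\ge2$ and $K\ge1$ there is a non-adaptive $(q,\delta,0.4)$ insdel LDC with*
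$$n=K\,m^{m^2},\qquad q\le K\,m^{cm},\qquad M\le K\,2^{m^{cm}}.$$
*The decoder runs in time $(Km^m)^{O(1)}$, and each codeword bit is computable in time $n^{O(1)}$.*

### 5.1 The Code

**Parameters.** Let $d=m(m-1)$ and let $p$ be a prime with $d<p\le2d$. Set
$$T=(2m+5)(d+1),\qquad R=10pT^2,\qquad D=R^{m+2},\qquad Z=2DT^m,$$
$$A=1000(m+3)DZ,\qquad W=1000A^2,\qquad \Gamma=2AD^{m+1},\qquad N=2\Gamma^W.$$
All of these except $\Gamma$ and $N$ are $m^{O(m)}$, and so is $\log N$. Let $\delta=\beta/1000$, with $\beta$ from Lemma 4.1.

**The polynomial.** Let $\mathcal I=\{0,\dots,m-1\}^m$. For $\nu\in\mathcal I$, put $v(\nu)=(1,\nu_1,\dots,\nu_m)$ and define over $\mathbb F_p$
$$P_\nu(X_0,\dots,X_m)=\prod_{k=1}^m\ \prod_{\substack{0\le r<m\\ r\ne\nu_k}}\frac{X_k-rX_0}{\nu_k-r}.$$
This polynomial is homogeneous of degree $d$. Its value at $v(\nu')$ is $1$ if $\nu'=\nu$ and $0$ otherwise.

Split the message into $K$ parts of $m^{m^2}$ bits. Index the bits of one part $x$ by $i=(i_1,\dots,i_m)\in\mathcal I^m$, and define
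$$F(z_1,\dots,z_m)=\sum_{i\in\mathcal I^m}x_i\prod_{j=1}^mP_{i_j}(z_j),\qquad z_j\in\mathbb F_p^{m+1}.$$
Then $F$ is homogeneous of degree $d$ in each $z_j$, and $F(v(i_1),\dots,v(i_m))=x_i$.

**Coordinates of a position.** For each scale $w\in\{0,\dots,W-1\}$, put $S_j=AD^j\Gamma^w$ for $0\le j\le m+1$. For real $\xi$ and $1\le j\le m$, define
$$z_j(\xi)=\Big(\big\lfloor \xi/(S_jR^k)\big\rfloor\bmod p\Big)_{k=0}^{m},\qquad F^{(w)}(\xi)=F\big(z_1(\xi),\dots,z_m(\xi)\big).$$
The dependence of $S_j$ and $z_j$ on $w$ is left implicit. The vectors $z_j,\dots,z_m$ are constant between consecutive multiples of $S_j$.

**The codeword.** For $0\le a<N$, the payload $\mu_a$ consists of the *address* $a$ and, for each of the $K$ parts, the values $F^{(0)}(a),\dots,F^{(W-1)}(a)$. The codeword is
$$s=\Pi(\mu_0)\,\Pi(\mu_1)\cdots\Pi(\mu_{N-1}).$$
Packets have length $\ell=O(\log N+KW\log p)\le Km^{O(m)}$. The block length is $M=N\ell\le K2^{m^{O(m)}}$, and $M/2=\ell\Gamma^W$.

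### 5.2 Decoding from an Approximate Progression

Fix a scale $w$, a part $x$, and an index $i$. Define
$$V_j=\sum_{k=0}^m v(i_j)_k\,R^k,\qquad \sigma_j=S_j\Big(V_j+\frac1{2T}\Big).$$
We have $1\le V_j\le R^{m+1}-1$, so $S_j\le\sigma_j\le S_{j+1}/R$.

A step of length $\sigma_j$ adds $v(i_j)$ to $z_j$, except for occasional carries. The extra drift $1/(2T)$ keeps repeated steps from lingering near a multiple of $S_j$. Call $\xi$ **$j$-safe** if its distance from every multiple of $S_j$ exceeds $S_j/(10T)$. Write $\mathbf e_j$ for the $j$th unit vector.

**Lemma 5.2.** *Let $\xi(\tau)\in\mathbb R$ and $Y(\tau)\in\mathbb F_p$, for $\tau\in\{0,\dots,T-1\}^m$, satisfy:*

1. *$|\xi(\tau+\mathbf e_j)-\xi(\tau)-\sigma_j|\le S_j/(4T)$ whenever $\tau_j<T-1$;*
2. *$Y(\tau)=F^{(w)}(\xi(\tau))$ whenever $\xi(\tau)$ is $1$-safe.*

*Then $x_i$ can be computed from $Y$ alone in time $T^{O(m)}$.*

*Proof.* Put $Y_0=Y$. For $1\le j\le m$ and $\tau$ with $\tau_1=\dots=\tau_j=0$, let $Y_j(\tau)$ be the most frequent of the $T-d$ values
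$$\frac1{d!}\sum_{r=0}^d(-1)^{d-r}\binom dr\,Y_{j-1}\big(\tau+(r_0+r)\mathbf e_j\big),\qquad 0\le r_0<T-d. \tag{2}$$
We prove by induction on $j$ that, if $j=m$ or $\xi(\tau)$ is $(j+1)$-safe, then
$$Y_j(\tau)=F\big(v(i_1),\dots,v(i_j),\,z_{j+1}(\xi(\tau)),\dots,z_m(\xi(\tau))\big). \tag{3}$$
The case $j=0$ is condition 2. The case $j=m$ says $Y_m(0)=x_i$, which proves the lemma.

For the inductive step write $v=v(i_j)$ and $\xi_r=\xi(\tau+r\mathbf e_j)$. By condition 1,
$$\xi_r=\xi_0+S_j(rV_j+\theta_r),\qquad \theta_0=0,\qquad \theta_{r+1}-\theta_r\in\Big[\frac1{4T},\frac3{4T}\Big].$$
In particular $0\le\theta_r\le3/4$. We make three observations.

*The higher coordinates do not change.* We have $0\le\xi_r-\xi_0\le TS_{j+1}/R\le S_{j+1}/(10T)$. If $j<m$, then $\xi_0$ is $(j+1)$-safe, so $z_{j+1},\dots,z_m$ take the same values at all $\xi_r$.

*At most one $\xi_r$ is not $j$-safe.* Modulo $1$, the number $\xi_r/S_j$ equals $\xi_0/S_j+\theta_r$. Two values $\theta_r$ differ by at least $1/(4T)$ and at most $3/4$. So two of these numbers cannot both be within $1/(10T)$ of an integer.

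*Each coordinate of $z_j$ carries at most once.* Since $p$ divides $R$,
$$z_j(\xi_r)_k\equiv rv_k+\Big\lfloor\frac{\xi_0}{S_jR^k}+\omega_{k,r}\Big\rfloor\pmod p,\qquad \omega_{k,r}=r\sum_{l<k}v_lR^{l-k}+\frac{\theta_r}{R^k}.$$
The sequence $\omega_{k,r}$ increases with $r$. It is at most $3/4$ for $k=0$, and at most $(Tm+1)/(R-1)<1$ for $k\ge1$. So the floor changes at most once as $r$ runs from $0$ to $T-1$.

Call a run $r_0,\dots,r_0+d$ *spoiled* if it contains a point that is not $j$-safe, or if one of the $m+1$ floors changes within it. At most $(m+2)(d+1)$ runs are spoiled. This is less than half of the $T-d=(2m+4)(d+1)+1$ runs.

On an unspoiled run, the inductive hypothesis shows that the values of $Y_{j-1}$ are $G(z+rv)$ for $r=0,\dots,d$. Here $z$ is a fixed vector, and $G$ is $F$ as a function of its $j$th argument, with the other arguments fixed as in (3). Since $G$ is homogeneous of degree $d$, the polynomial $r\mapsto G(z+rv)$ has degree at most $d$, and its coefficient of $r^d$ is $G(v)$. Its $d$th finite difference is therefore $d!\,G(v)$, and $d!$ is invertible because $p>d$. So (2) equals $G(v)$ for a majority of runs, which proves (3). ∎

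### 5.3 The Decoder

Let $\mathcal R=\{\frac12,\frac12+\frac1D,\dots,2\}$ be the set of candidate stretches, and let $\kappa=\lceil8\ln(100Z)\rceil$. To decode bit $i$ of a given part, the decoder proceeds as follows.

1. Choose uniformly a scale $w\in\{0,\dots,W-1\}$, a $(w+1)$-cell $I\subseteq[0,M/2)$, and a point $u_0$ in the first half of $I$.
2. For every $\hat\rho\in\mathcal R$ and $\tau\in\{0,\dots,T-1\}^m$, put
$$h_j(\hat\rho)=\lfloor\ell\sigma_j/\hat\rho\rfloor,\qquad u(\hat\rho,\tau)=u_0+\sum_{j=1}^m\tau_jh_j(\hat\rho).$$
These points, together with $u_1=u_0+\ell S_1$, are the *anchors*. There are at most $Z$ of them, and $u_0$ is one of them.
3. For each anchor $u$, choose $\kappa$ independent uniform points $t\in[u,u+\ell S_0)$. Query $y[t,t+3\ell)$ for all these points.
4. Apply Read to every queried window. For each anchor $u$, let $\hat a(u)$ be a median of the addresses returned. Let $\hat Y(u)$ be the most frequent value returned for $F^{(w)}$ of the given part.
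5. Let $\hat\rho\in\mathcal R$ be closest to $(\hat a(u_1)-\hat a(u_0))/S_1$. Apply the procedure of Lemma 5.2 to $Y(\tau)=\hat Y(u(\hat\rho,\tau))$.

Steps 1–3 do not depend on $y$, and steps 4 and 5 make no queries. So the decoder is non-adaptive.

*Proof of Theorem 5.1.* The decoder makes at most $3\ell\kappa Z\le Km^{O(m)}$ queries. The time bounds follow from the descriptions of the code and the decoder.

Fix $y$ with $ED(s,y)\le\delta M$, and let $\psi,g,e$ be as in Section 3. Let $f(t)=1$ if $t$ is not quiet, and $f(t)=0$ otherwise. On $[0,M/2)$, the mean of $e$ is at most $2\delta$. Each $e(t)$ contributes to at most $3\ell$ windows, so the mean of $f$ is at most $6\delta/\beta$.

*The cell is good.* Let $\rho$ and $\rho'$ be the means of $g$ and $f$ on $I$. By Markov's inequality,
$$\Pr[\,|\rho-1|>1/2\,]\le4\delta\le0.004,\qquad \Pr[\rho'>1/5]\le30\delta/\beta=0.03.$$
Apply Lemma 4.3 to $g$ and to $f$, noting that $16A^2/W=0.016$. Except with total probability $0.066$, we have $\rho\in[1/2,2]$ and $\rho'\le1/5$, and both functions are flat on $I$. Fix such $w$ and $I$.

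*All jumps are accurate.* We want the following inequalities:
$$|\psi(u+h)-\psi(u)-\rho h|\le h/D \tag{4}$$
for the pairs $(u,h)$ listed below, and
$$f[u,u+\ell S_0)\le(\rho'+1/D)\,\ell S_0\quad\text{for every anchor }u. \tag{5}$$
The pairs in (4) are:

- $(u,\ell S_0)$ for every anchor $u$;
- $(u_0,\ell S_1)$;
- $(u(\hat\rho,\tau),h_j(\hat\rho))$ for all $\hat\rho$, $j$, and $\tau$ with $\tau_j<T-1$.

This makes at most $(m+3)Z$ inequalities. In each of them, $u-u_0$ does not depend on $u_0$, and $h\ge\ell S_0=A\ell\Gamma^w$. Also $u+h-u_0\le\ell S_{m+1}=|I|/2$. To see this, note that $\sum_jTh_j(\hat\rho)\le4T\ell S_{m+1}/R\le\ell S_{m+1}/2$ and $\ell S_1+\ell S_0\le\ell S_{m+1}/2$.

Since $\psi(u+h)-\psi(u)=g[u,u+h)$, Lemma 4.4 and Markov's inequality show that each inequality fails with probability at most $10D/A$. So all of them hold except with probability $0.01$. Fix such a $u_0$.

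*All anchors are read correctly.* By (5), each point sampled in step 3 is quiet with probability at least $3/4$. By Hoeffding's inequality, except with probability $Ze^{-\kappa/8}\le0.01$, more than half of the samples are quiet at every anchor. Assume this.

Consider a quiet sample at an anchor $u$. By Lemma 4.1 and (4), it returns a payload $\mu_a$ with
$$|a-\psi(u)/\ell|\le3S_0+3\le6S_0\le S_1/(10T).$$
Therefore
$$|\hat a(u)-\psi(u)/\ell|\le6S_0. \tag{6}$$
Moreover, if $\psi(u)/\ell$ is $1$-safe, then $\hat Y(u)=F^{(w)}(\psi(u)/\ell)$.

*The right stretch is selected.* Recall that $S_1=DS_0$. By (4) and (6), the number $(\hat a(u_1)-\hat a(u_0))/S_1$ is within $13/D$ of $\rho$. So the stretch chosen in step 5 satisfies $|\hat\rho-\rho|\le14/D$.

Put $\xi(\tau)=\psi(u(\hat\rho,\tau))/\ell$. Condition 2 of Lemma 5.2 was shown above. For condition 1, write $h_j=h_j(\hat\rho)$. Then $|\hat\rho h_j-\ell\sigma_j|\le2\le\ell$ and $h_j\le2\ell S_jR^{m+1}$. Hence (4) gives
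$$|\xi(\tau+\mathbf e_j)-\xi(\tau)-\sigma_j|\le\frac{15h_j}{\ell D}+1\le\frac{31S_j}{R}\le\frac{S_j}{4T}.$$

By Lemma 5.2 the output is $x_i$. The total failure probability is at most $0.086<0.1$. ∎

## 6 Applications: Subpolynomial Query Complexity and Near-Linear Length

The two constructions announced in Section 2 are different parameter choices in Theorem 5.1. In both, we pad the message with zeros.

*Proof of Theorem 2.1.* Take $K=1$ and the least $m$ with $m^{m^2}\ge n$. Then $m^2\log m=\Theta(\log n)$, so $m\log m=\Theta(\sqrt{\log n\log\log n})$. ∎

*Proof of Theorem 2.2.* For $m$ with $m^{m^2}\le n$, take $K=\lceil n/m^{m^2}\rceil$. Then
$$q\le2n\,m^{cm-m^2},\qquad M\le n\,2^{m^{cm}}.$$
For the first claim, let $m$ be the largest integer with $m^{cm}\le\sqrt{\log n}$. Then $m\log m=\Theta(\log\log n)$, and $m^2\log m=\Theta((\log\log n)^2/\log\log\log n)$. For the second claim, let $m$ be a large enough constant depending on $B$. ∎

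## 7 Block Length vs Query Complexity

We prove the following explicit form of Theorem 2.3.

**Theorem 7.1.** *Let $0<\delta<1$, $0<\varepsilon\le1/2$, $M\ge2$, and $H=\lceil\log M\rceil$. Every non-adaptive binary $(q,\delta,\varepsilon)$ deletion LDC satisfies*
$$n\le\frac4{\varepsilon^2}\left(\frac{25(H+1)^2\ln(2q/\varepsilon)}{\delta}\right)^{\lfloor\log q\rfloor+1}.$$

As in [BCGLZZ21, G24], we delete at random at many scales, and we finish with the information bound of [KT00]. The new step is a single small random sample of the codeword from which any query set can be simulated. It uses the heavy path decomposition [ST83] and resembles the universal trees studied for parity games [CDFJLP19].

**The channel.** Put $\eta=\delta/(3(H+1))$ and $r_j=\lceil\eta2^j\rceil$ for $0\le j\le H$. Let $B_0=1$ and $B_j=2B_{j-1}+r_j-1$. Then $B_j\le(1+\delta/3)2^j$.

Take the complete binary tree with leaves $0,\dots,2^H-1$ at level $0$ and its root at level $H$. Give each node $v$ at level $j$ an independent uniform value $U_v\in\{0,\dots,r_j-1\}$. For a leaf $t$ with binary digits $t_j$, set
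$$\phi(t)=\sum_{j<H}t_jB_j+\sum_{v\text{ on the path from the root to }t}U_v.$$
By induction on $j$, the terms coming from the subtree of a level-$j$ node sum to a number in $[0,B_j)$. Hence $\phi$ is strictly increasing. Also, for $t<M$,
$$\phi(t)\le(1+\delta/3)t+\eta2^{H+1}<t+\delta M.$$
On input $s$, the channel outputs $y_t=s_{\phi(t)}$ for $0\le t<\lceil(1-\delta)M\rceil$. This is a subsequence of $s$ of fixed length, obtained by at most $\delta M$ deletions.

Let $I_j$ be the set of integers in $[-2^{j+2},2^{j+2})$.

**Lemma 7.2.** *Any set $\mathcal Q$ of between $1$ and $q$ leaves can be arranged as a rooted tree of height at most $\lfloor\log q\rfloor$, with parent map $\pi$ and labels $j(t)\in\{0,\dots,H\}$, so that siblings have distinct labels and the following holds.*

*After conditioning on a suitable set of the variables $U_v$, the differences $\phi(t)-\phi(\pi(t))$ for $t\in\mathcal Q$ are independent. Each is uniform on an interval of $r_{j(t)}$ integers inside $I_{j(t)}$. For the root of $\mathcal Q$, the term $\phi(\pi(t))$ is read as $0$.*

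*Proof.* Consider the subtree of the binary tree spanned by the root and $\mathcal Q$. At each internal node, call one child with the most leaves of $\mathcal Q$ *heavy*. Call the other child *light* if it belongs to the subtree.

Each $t\in\mathcal Q$ ends a unique maximal path that always descends to the heavy child. Its top node $v(t)$ is light or is the root. Let $j(t)$ be the level of $v(t)$. If $v(t)$ is light, let $\pi(t)$ be the leaf that ends the heavy path through the parent of $v(t)$.

A light node has at most half of the leaves of $\mathcal Q$ that lie below its parent. This gives the height bound. Light nodes attached to the same heavy path lie at distinct levels, so siblings have distinct labels.

Condition on $U_v$ for all heavy nodes $v$. Below the node where the paths to $t$ and $\pi(t)$ split, every node on these paths except $v(t)$ is heavy. So $\phi(t)-\phi(\pi(t))$ equals $U_{v(t)}$ plus a constant. Its absolute value is less than $2B_{j(t)}\le2^{j(t)+2}$. For the root of $\mathcal Q$, the value $\phi(t)$ is likewise $U_{v(t)}$ plus a constant, and it lies in $[0,B_H)$. The nodes $v(t)$ are distinct, which gives independence. ∎

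*Proof of Theorem 7.1.* Let $k=\lceil(8/\eta)\ln(2q/\varepsilon)\rceil$. Build a random tree $\mathcal U$ of depth $\lfloor\log q\rfloor+1$, each of whose vertices has an integer position. The root has position $0$. Every internal vertex has one ordered list of $k$ children for each $j\in\{0,\dots,H\}$. A child in list $j$ has the position of its parent plus an independent uniform offset from $I_j$.

Let $X$ consist of the bits of $C(x)$ at the positions of the non-root vertices, with $0$ for positions outside the codeword. Its length satisfies
$$|X|\le2\big((H+1)k\big)^{\lfloor\log q\rfloor+1}.$$

We show how to predict any $x_i$ from $\mathcal U$ and $X$. Toss the decoder's coins to obtain its query set $\mathcal Q$, which we may assume is nonempty. Sample the variables on which Lemma 7.2 conditions.

Now embed $\mathcal Q$ in $\mathcal U$ from the top down. To place $t$, scan list $j(t)$ of the image of $\pi(t)$, or of the root of $\mathcal U$ if $t$ has no parent. Take the first child whose offset lies in the interval that Lemma 7.2 prescribes for $t$.

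Each child qualifies with probability $r_{j(t)}/2^{j(t)+3}\ge\eta/8$. So a scan fails with probability at most $e^{-k\eta/8}\le\varepsilon/(2q)$. A successful scan yields a uniform element of the prescribed interval. Different elements of $\mathcal Q$ use different lists, so the scans are independent.

The embedded positions can therefore be coupled to equal $(\phi(t))_{t\in\mathcal Q}$ except with probability $\varepsilon/2$. Feeding the corresponding bits of $X$ to the decoder predicts $x_i$ with probability at least $1/2+\varepsilon/2$.

Finally, let $x$ be uniform. The tree $\mathcal U$ is independent of $x$, and the bits of $x$ are independent. Writing $H_2$ for binary entropy, Fano's inequality gives
$$|X|\ge I(x;X\mid\mathcal U)\ge\sum_iI(x_i;X,\mathcal U)\ge n\Big(1-H_2\big(\tfrac12+\tfrac\varepsilon2\big)\Big)\ge\frac{n\varepsilon^2}2.$$
Since $k\le25(H+1)\ln(2q/\varepsilon)/\delta$, the theorem follows. ∎

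*Proof of Theorem 2.3 and Corollary 2.4.* We may assume $q\le M$. Taking logarithms in Theorem 7.1 then gives Theorem 2.3. In particular $\log n=O\big(\log^2\max(q,\log M)\big)$, which is the lower bound in Corollary 2.4. The upper bound is Theorem 2.1. ∎
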